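\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{ques}{Question}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}

\title{A trichotomy for blowups with a linear part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brada\v{c}, Liu, Wu and Xu asked when positive clique density forces a blowup of almost linear size in a given class of graphs. Conlon, Fox and Sudakov asked whether forbidding an induced subgraph forces a biclique, in the graph or its complement, with one part linear and the other polynomial. We classify all hereditary classes by the size of this second part. Consider sparse $n$-vertex graphs with no induced copy of $H$, and let $s$ be the largest size that can be guaranteed for a set sending no edges to $\Omega(n)$ other vertices. Exactly three behaviours occur.
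\begin{itemize}
\item If $H$ is triangle-free, then $s=n^{\Theta(1)}$. This proves the sparse linear conjecture for every triangle-free graph. It was known for almost-bipartite graphs.
\item If $H$ contains a triangle and has an orientation in which all triangles are directed cycles, then $2^{(\log n)^{\Omega(1)}}\le s\le 2^{O((\log n)^{3/4})}$.
\item For every other $H$, we have $s=(\log n)^{\Theta(1)}$.
\end{itemize}
As consequences, we characterize the hereditary classes that satisfy the Conlon--Fox--Sudakov conjecture, and we obtain the same trichotomy for the blowups forced by positive clique density.
\end{abstract}

\section{Introduction}
\subsection{Overview}
Write $\varrho_r(G)$ for the proportion of $r$-sets of vertices of $G$ that are cliques. Nikiforov~\cite{Nik} proved that an $n$-vertex graph with $\varrho_r(G)=\Omega(1)$ contains a blowup of $K_r$ with parts of size $\Omega(\log n)$. Much larger blowups exist in structured graphs. Dense incomparability graphs contain bicliques with parts of size $\Omega(n/\log n)$~\cite{FPT}, and so do the complements of sufficiently sparse ordered graphs with no long induced monotone path~\cite{PT}. Brada\v{c}, Liu, Wu and Xu~\cite{BLWX} showed that clique density is what drives these results, and asked, for a general class of graphs, which clique densities force a near-linear blowup. Their bounds for monotone paths were recently made exact by Hu, Lyu and Yang~\cite{HLY}.

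A class is \emph{hereditary} if it is closed under taking induced subgraphs, and \emph{proper} if it omits some graph. A graph is \emph{$H$-free} if it has no induced copy of $H$. In most hereditary classes one cannot make both parts of a biclique almost linear, as complements of random graphs of large girth show; see~\cite{CSSS} for the classes, defined by finitely many forbidden graphs, in which $G$ or $\overline G$ has a linear biclique. One can, however, always ask for a single linear part.

\begin{ques}\label{q:main}
Given a hereditary class, how large can the other parts of a blowup be if one part is required to have linear size?
\end{ques}

An \emph{$(a,b)$-pair} consists of disjoint vertex sets $A,B$ with $|A|\ge a$ and $|B|\ge b$. It is \emph{complete} if all edges between $A$ and $B$ are present, \emph{anticomplete} if none are, and \emph{pure} in either case. Erd\H{o}s, Hajnal and Pach~\cite{EHP} proved that $H$-free graphs have pure pairs with both sides of polynomial size. Conlon, Fox and Sudakov~\cite[Problem 3.13]{CFS} proposed that large $H$-free graphs even have a pure $(n^\eps,\eps n)$-pair, where $\eps=\eps(H)>0$.

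Call an $n$-vertex graph \emph{$\eps$-sparse} if its maximum degree is at most $\eps n$. By a theorem of R\"odl~\cite{Rodl}, their conjecture reduces to the \emph{sparse linear conjecture}, which asks for an anticomplete $(n^\eps,\eps n)$-pair in every large $\eps$-sparse $H$-free graph. The strongest result towards it that we know of is due to Chudnovsky, Fox, Scott, Seymour and Spirkl~\cite{CFSSS}. They proved it when $H$ is \emph{almost-bipartite}, meaning that $H$ is triangle-free and has an independent set whose removal leaves maximum degree at most one. Such graphs are $3$-colourable.

\subsection{Our contributions}
\subsubsection{The trichotomy}
Let $\cT$ be the class of triangle-free graphs. Let $\cC$ be the class of graphs that have an orientation in which every triangle is a directed cycle. Then $\cC$ contains $\cT$ and all $3$-colourable graphs, but no odd wheel, and in particular not $K_4$. For a class $\cG$, let $s_\cG(n,\eps)$ be the largest integer $s\le n$ such that every $\eps$-sparse $n$-vertex graph in $\cG$ has an anticomplete $(s,\eps n)$-pair. Our main result says that $\cT$ and $\cC$ are the only obstructions.

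\begin{theorem}\label{thm:main}
Let $\cG$ be a proper hereditary class. For every sufficiently small $\eps>0$ there are $c,C>0$ such that the following hold for all large $n$.
\begin{enumerate}
\item[\rm(1)] If $\cT\not\subseteq\cG$, then $s_\cG(n,\eps)\ge n^c$.
\item[\rm(2)] If $\cT\subseteq\cG$ and $\cC\not\subseteq\cG$, then $2^{(\log n)^c}\le s_\cG(n,\eps)\le 2^{C(\log n)^{3/4}}$.
\item[\rm(3)] If $\cC\subseteq\cG$, then $(\log n)^c\le s_\cG(n,\eps)\le C(\log n)^2$.
\end{enumerate}
\end{theorem}

For the class of $H$-free graphs, the three cases are $H\in\cT$, $H\in\cC\setminus\cT$ and $H\notin\cC$. In particular, \emph{the sparse linear conjecture holds for $H$ if and only if $H$ is triangle-free}. Theorem~\ref{thm:main} is an immediate consequence of the next two theorems. The main work lies in the first two parts of the following one.

\begin{theorem}\label{thm:lower}
For every graph $H$ there is $\eps>0$ such that every $\eps$-sparse $H$-free graph on sufficiently many vertices $n$ has an anticomplete $(s,\eps n)$-pair, where
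\[
{\rm(1)}\ \ s=n^\eps\ \text{ if }H\in\cT,\qquad
{\rm(2)}\ \ s=2^{(\log n)^\eps}\ \text{ if }H\in\cC,\qquad
{\rm(3)}\ \ s=(\log n)^\eps\ \text{ for every }H.
\]
\end{theorem}

\begin{theorem}\label{thm:upper}
For every $\eps>0$ there is $C$ such that, for all large $n$, there are $\eps$-sparse $n$-vertex graphs $G_1\in\cT$ and $G_2\in\cC$ with no anticomplete $(2^{C(\log n)^{3/4}},\eps n)$-pair and no anticomplete $(C(\log n)^2,\eps n)$-pair, respectively.
\end{theorem}

We prove Theorem~\ref{thm:lower}(1) by winning an online Ramsey game. A different game, played on a fixed vertex set, is used in~\cite{CFSSS}. Our basic move resamples an independent neighbourhood, an idea that appears there and in the work of Gir\~ao, Hunter and Wigderson~\cite{GHW}. For Theorem~\ref{thm:lower}(2) we prove an embedding theorem for graphs that expand in only one direction along each edge. It combines an entropy regularization, in the spirit of correlation rounding~\cite{RT} and of Nair's description of hypercontractivity~\cite{Nair}, with a counting lemma of Kelley--Meka type~\cite{KM,KLM,FHHK}.

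\subsubsection{Pure pairs and clique density}
Theorem~\ref{thm:main} settles the problem of Conlon, Fox and Sudakov for all hereditary classes. Write $\overline\cG$ for the class of complements of graphs in $\cG$.

\begin{cor}\label{cor:pure}
Let $\cG$ be hereditary. There is $\eps>0$ such that every large $G\in\cG$ has a pure $(n^\eps,\eps n)$-pair if and only if neither $\cG$ nor $\overline\cG$ contains $\cT$. The same holds with $2^{(\log n)^\eps}$ in place of $n^\eps$ and $\cC$ in place of $\cT$.
\end{cor}

It also answers Question~\ref{q:main} under the clique density condition of~\cite{BLWX}.

\begin{cor}\label{cor:clique}
Let $\cG$ be a proper hereditary class and $t\ge2$. There are $r$ and $c>0$ such that, for every $\rho>0$, every large $G\in\cG$ with $\varrho_r(G)\ge\rho$ contains a complete $t$-partite subgraph with one part of size $\Omega_\rho(n)$ and the others of size at least $n^c$, $2^{(\log n)^c}$ or $(\log n)^c$, according as $\overline\cG$ falls under case {\rm(1)}, {\rm(2)} or {\rm(3)} of Theorem~\ref{thm:main}. In the last two cases, no choice of $r$ gives parts larger than the upper bounds of that theorem.
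\end{cor}

\noindent\textbf{Structure of the paper.} Section~\ref{sec:tools} collects tools and proves Theorem~\ref{thm:lower}(3). Parts (1) and (2) are proved in Sections~\ref{sec:T} and~\ref{sec:C}. The constructions for Theorem~\ref{thm:upper} are in Section~\ref{sec:upper}, and the corollaries are derived in Section~\ref{sec:cor}. We end with open problems in Section~\ref{sec:end}.

\section{Tools and some auxiliary results}\label{sec:tools}
Logarithms are to base $2$, and probability spaces are finite. The host graph $G$ has vertex set $V$ of size $n$, and $E\subseteq V^2$ is its set of ordered adjacent pairs. The graph $H$ has vertex set $[h]$, and we may assume $h\ge2$.

\begin{lemma}\label{lem:expand}
Let $s\le\eps n$ be a positive integer, and suppose that $G$ has no anticomplete $(s,\eps n)$-pair.
\begin{enumerate}
\item[\rm(a)] If $|A|\ge s$, then fewer than $4\eps n$ vertices have fewer than $|A|/2s$ neighbours in $A$.
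\item[\rm(b)] If $|B|\ge4\eps n$, then fewer than $s$ vertices have fewer than $|B|/2s$ neighbours in $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $|A|\ge s$ and $|B|\ge4\eps n$. For each $s$-subset of $A$, at most $\eps n+s\le|B|/2$ vertices have no neighbour in it. Averaging over these subsets gives $|E\cap(A\times B)|\ge|A||B|/2s$, which implies both statements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(3)]
Let $\eps\le1/(20h)$, $s=\lceil(\log n)^\eps\rceil$ and $t=(2s)^h$, and suppose there is no anticomplete $(s,\eps n)$-pair. We build disjoint sets $T_1,\dots,T_h$ such that $T_i$ is complete to $T_j$ if $ij\in E(H)$, and anticomplete otherwise. This gives an induced $H$.

Suppose $T_1,\dots,T_j$ have been built, where $j<h$, and have sizes between $(2s)^{h-j+1}$ and $t$. By Lemma~\ref{lem:expand}(a) and sparsity, at least $n/2$ other vertices have at least $|T_i|/2s$ neighbours and at least $|T_i|/2$ non-neighbours in each $T_i$. Since $t2^{ht}\le n/2$, some $t$ of them have the same neighbourhood in $\bigcup_i T_i$. Take these as $T_{j+1}$, and shrink each $T_i$ to their neighbours or their non-neighbours, as required.
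\end{proof}

The next lemma is the standard fact that locally dense graphs contain many cliques.

\begin{lemma}\label{lem:local}
Let $0<\delta<1$ and $\gamma=(\delta/2)^{h^2}$. Let $q$ be a symmetric $[0,1]$-valued function of two variables on a probability space. If $\E\prod_{u<v\le h}q(\lambda_u,\lambda_v)<\gamma$, then there is a $[0,1]$-valued $w$ with $\E w\ge\gamma$ and $\E\,q(\lambda,\lambda')w(\lambda)w(\lambda')\le\delta(\E w)^2$.
\end{lemma}
\begin{proof}
Suppose not. Then for any such $w$ with $\E w=m\ge\gamma$, the points $\lambda$ with $\E_{\lambda'}q(\lambda,\lambda')w(\lambda')\ge\delta m/2$ carry $w$-mass at least $\delta m/2$. Choose $\lambda_1,\dots,\lambda_h$ in turn among such points, using $w=\prod_{u<v}q(\lambda_u,\cdot)$ at step $v$. This shows that the expectation is at least $\prod_{v\le h}(\delta/2)^v\ge\gamma$.
\end{proof}

Our counting lemma is a variant of those in~\cite{KLM,FHHK}, and Step~3 below is the positivity argument of Kelley and Meka~\cite{KM}. Given $\eta$ and $C$, call a function $g\colon\Omega\times\Omega'\to[0,L]$ \emph{$L$-spread} if $\E g\ge1-\eta$ and
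\begin{equation}\label{eq:spread}
\E\,g(x,y)\phi(x)\psi(y)\le(1+\eta)\,\E\phi\,\E\psi+L^{-C\log L}
\end{equation}
for all $[0,1]$-valued $\phi,\psi$. By averaging over level sets, it is enough to check~\eqref{eq:spread} for indicator functions.

\begin{lemma}\label{lem:count}
For every $h$ there are $\eta>0$ and $C$ such that the following holds for all $L\ge2$. If $\Omega_1,\dots,\Omega_h$ are probability spaces and $g_{uv}$ is $L$-spread on $\Omega_u\times\Omega_v$ for all $u<v$, then $\prod_{u<v}g_{uv}(x_u,x_v)>0$ for some $x_1,\dots,x_h$.
\end{lemma}
\begin{proof}
Put $\delta_1=\frac12(122h)^{-h}$, $\delta_{u+1}=\delta_u^2/6h$ and $\eta=\delta_h$. Let $p=O_h(\log L)$ be an even integer with $2^p>h2^{h+1}L^{h^2}$. We take $C$ large in terms of $h$.

\medskip\noindent\textbf{Step 1. Upper counting.} Consider a product of $k=O_h(p)$ factors, each of which is some $g_{uv}$ evaluated at two of a collection of independent variables, with no two factors using the same pair of variables. We claim its mean is at most $(1+2\eta)^k$. Single out one factor and fix all variables except its own two. The other factors multiply to $L^{k-1}\phi(x)\psi(y)$ with $\phi,\psi\in[0,1]$. So the mean is at most $1+\eta$ times the mean of the other factors, plus $L^{k-1-C\log L}\le\eta$. The claim follows by induction.

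\medskip\noindent\textbf{Step 2. Cleaning.} For $u=h,h-1,\dots,1$, let $S_u$ be the set of $x\in\Omega_u$ with $\E_y\,g_{uv}(x,y)\one_{S_v}(y)\ge1-\delta_u$ for all $v>u$. Then $S_u$ has measure at least $1-\delta_u$. Indeed, assume this for all $v>u$, and let $\beta$ be the measure of the points $x$ that fail for a given $v$. Two applications of~\eqref{eq:spread} give
\[
1-4\delta_v\le\E\,g_{uv}\one_{S_v}\le(1-\delta_u)\beta+(1+\eta)(1-\beta)+\eta ,
\]
so $\beta\le6\delta_v/\delta_u\le\delta_u/h$.

\medskip\noindent\textbf{Step 3. Common neighbourhoods.} Fix $v$, and put $f_u=g_{uv}\one_{S_v}$ and $\theta_r=(122h)^{r-1}\delta_1$. We show for $r<v$ that the tuples in $S_1\times\dots\times S_r$ with $\E_y\prod_{u\le r}f_u(x_u,y)<1-\theta_r$ have measure at most $r2^{-p}$. For $r=1$ there are none.

For $r>1$, let $\theta=\theta_{r-1}$, and let $\mathcal A$ be the set of non-exceptional tuples in $S_1\times\dots\times S_{r-1}$. For $a\in\mathcal A$, let $F_a$ be the function $\prod_{u<r}f_u(a_u,\cdot)$ divided by its mean. For $b\in S_r$, let $F_b$ be $f_r(b,\cdot)$ divided by its mean. Both means are at least $1-\theta$. Put $Z(a,a')=\langle F_a-1,F_{a'}-1\rangle=\langle F_a,F_{a'}\rangle-1$. Integrating with respect to the product measure,
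\[
\int_{\mathcal A^2}Z^j=\E_{y_1,\dots,y_j}\Big(\int_{\mathcal A}\prod_{i\le j}(F_a(y_i)-1)\Big)^2\ge0\qquad\text{for all }j.
\]
So, with $q=\lceil p/(8h\theta)\rceil$, Step~1 gives
\[
(8h\theta)^{-p}\int_{\mathcal A^2}Z^p\le\binom qp\int_{\mathcal A^2}Z^p\le\int_{\mathcal A^2}(1+Z)^q\le(1-\theta)^{-2q}(1+2\eta)^{2hq}\le e^{2p}.
\]
Hence $\int Z^p\le(60h\theta)^p$, and the same holds with $S_r$ in place of $\mathcal A$. Expanding and applying Cauchy--Schwarz in $y_1,\dots,y_p$, we get $\int_{\mathcal A\times S_r}\langle F_a-1,F_b-1\rangle^p\le(60h\theta)^p$. Thus $\langle F_a,F_b\rangle\ge1-120h\theta$ outside a set of measure $2^{-p}$. Since $(1-\theta)^2(1-120h\theta)\ge1-\theta_r$, this completes the induction.

\medskip
Finally, let $T_v=\E\prod_{u\le v}\one_{S_u}\prod_{u<u'\le v}g_{uu'}$. Then $T_1\ge\frac12$, and $T_v\ge\frac12T_{v-1}-h2^{-p}L^{h^2}$ by Step~3. Therefore $T_h\ge2^{-h}-2h2^{-p}L^{h^2}>0$.
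\end{proof}

We use mutual information $I(\cdot\,;\cdot\mid\cdot)$, the chain rule, Pinsker's inequality, and the following standard bounds for laws $P,Q$ with divergence $K=\mathrm{KL}(P\|Q)$:
\begin{equation}\label{eq:KL}
P\big(P/Q>2^M\big)\le\frac{K+1}{M},\qquad P(A)\le\frac{K+1}{\log(1/Q(A))}.
\end{equation}

In Sections~\ref{sec:T} and~\ref{sec:C} we argue by contradiction, using a sequence of counterexamples with $\eps\to0$ in which $n$ grows as fast as we like in terms of $\eps$. All objects depend on the index of the sequence, which we suppress, but constants do not. Limits are taken along a fixed non-principal ultrafilter, and statements are asserted for a set of indices in that ultrafilter.

\section{Lower bound for triangle-free graphs}\label{sec:T}
In this section we prove Theorem~\ref{thm:lower}(1). Let $H\in\cT$. Suppose that $\eps=o(1)$, and that $G$ is $\eps$-sparse and has no anticomplete $(s,\eps n)$-pair, where $s=\lceil n^\eps\rceil\le\eps n$. We find an induced copy of $H$.

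\subsection{Large sets of tuples}
For a fixed finite set $J$, call $T\subseteq V^J$ \emph{large} if $|T|\ge n^{|J|-o(1)}$, and \emph{small} otherwise. Finite unions of small sets are small. Preimages of small sets under the coordinate projections $\pi_K$, $K\subseteq J$, are small as well.

Let $T$ be large, with $|T|=\rho n^{|J|}$, and let $I\subseteq J$. Call $r\in V^{J\setminus I}$ \emph{heavy} if it has at least $\frac\rho2n^{|I|}$ extensions in $T$. The heavy $r$ account for at least half of $T$, so they form a large set. For heavy $r$ and $i\in I$, let $U_i(r)$ be the set of $i$th coordinates of the extensions of $r$. Then $|U_i(r)|\ge\rho n/2\ge s$.

\begin{lemma}\label{lem:attach}
Let $T\subseteq V^J$ be large, $I\subseteq J$ and $w\notin J$. There is a large $T'\subseteq V^{J\cup\{w\}}$ such that $\pi_KT'\subseteq\pi_KT$ whenever $K\subseteq J$ and $|K\cap I|\le1$. Moreover, in each $t\in T'$, the vertex $t_w$ is adjacent to $t_i$ for $i\in I$, and is distinct from and non-adjacent to $t_j$ for $j\in J\setminus I$.
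\end{lemma}
\begin{proof}
Fix a heavy $r$. By Lemma~\ref{lem:expand}(a) and sparsity, at least $n/2$ vertices $z$ have at least $|U_i(r)|/2s$ neighbours in each $U_i(r)$ and are distinct from and non-adjacent to the entries of $r$. Let $T'$ consist of all the resulting tuples $(r,(u_i)_{i\in I},z)$ with $u_i\in U_i(r)\cap N(z)$. It is large because $s=n^{o(1)}$. Each $(r,u_i)$ extends to a member of $T$, which gives the statement about projections.
\end{proof}

Lemma~\ref{lem:attach} loses control of the pairs inside $I$. To deal with this, we distinguish two kinds of non-edges. Call a pair $ij$ \emph{empty} in $T$ if $E\cap(\pi_iT\times\pi_jT)$ is small. Call it \emph{flexible} if $\pi_{ij}T$ consists of pairs of distinct non-adjacent vertices, and $E\cap(A\times B)$ is large whenever $\pi_{ij}T\cap(A\times B)$ is large. Emptiness persists when $\pi_iT$ and $\pi_jT$ shrink, and flexibility persists when $\pi_{ij}T$ shrinks.

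\begin{lemma}\label{lem:status}
Let $T\subseteq V^J$ be large.
\begin{enumerate}
\item[\rm(a)] If $\pi_{ij}T$ consists of pairs of distinct non-adjacent vertices, then $ij$ is empty or flexible in some large subset of $T$.
\item[\rm(b)] If $J=[h]$ and all pairs are flexible, then $G$ contains an induced copy of $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Keep only the tuples whose projection to $\{i,j\}$ is heavy. If $ij$ is not flexible now, take sets $A,B$ that witness this, and keep the tuples with $t_i\in A$ and $t_j\in B$. By heaviness these form a large set, and $ij$ is empty in it.

(b) We turn the edges $ij$ of $H$ into edges of $G$ one at a time. Take $I=\{i,j\}$. For each heavy $r$, the set $U_i(r)\times U_j(r)$ contains at least $\frac\rho2n^2$ pairs of $\pi_{ij}T$. Applying flexibility to the $r$ that minimizes $|E\cap(U_i(r)\times U_j(r))|$, we see that all these intersections are large, uniformly in $r$. Replace $T$ by the large set of all $(r,u_i,u_j)$ with $(u_i,u_j)$ in this intersection. The projection to every other pair only shrinks, so we can continue. At the end, each tuple induces $H$.
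\end{proof}

\subsection{A Ramsey game}
Builder and Painter play the following game, starting with no vertices. In each move, Builder chooses a set $I$ of existing vertices, and a new vertex $w$ is joined by edges to $I$. Painter then colours each pair $jw$ with $j\notin I$ either $0$ or $*$. A pair is \emph{intact} if Builder has never chosen a set containing both its ends. A \emph{clean copy} of $H$ is one whose edges are intact edges of the game and whose non-edges have colour $0$.

\begin{lemma}\label{lem:game}
For every $r$, Builder can force, in a bounded number of moves, a clean copy of $H$ or a set of $r$ vertices all of whose pairs are intact and coloured $*$.
\end{lemma}
\begin{proof}
For $r=1$, one move suffices. Let $r\ge2$. Builder maintains vertices $u_1,\dots,u_{j-1}$ that form a clean copy of $H[\{1,\dots,j-1\}]$, together with disjoint sets $B_1,\dots,B_{j-1}$ of other vertices. Each $B_i$ carries a separate unfinished run of the strategy for $r-1$, whose next move is some $I_i\subseteq B_i$. Builder plays
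\[
I=\{u_i:i<j,\ ij\in E(H)\}\ \cup\bigcup_{i<j,\ ij\notin E(H)}I_i .
\]
If $u_iw$ has colour $0$ for every $i<j$ with $ij\notin E(H)$, he sets $u_j=w$ and $B_j=\emptyset$. Otherwise he picks such an $i$ for which $u_iw$ has colour $*$, and adds $w$ to $B_i$ as the next vertex of that run.

Edges among the $u_i$ stay intact because $H$ is triangle-free. Pairs between $u_i$ and $B_i$ have colour $*$, and they stay intact because $I$ never both contains $u_i$ and meets $B_i$. Finally, $I\cap B_i$ is always empty or equal to the next move $I_i$ of that run. So when a run finishes, the pairs that are intact within the run are intact in the whole game.

After boundedly many moves, either $u_1,\dots,u_h$ form a clean copy of $H$, or some run finishes. That run gives a clean copy of $H$, or a set of $r-1$ vertices to which we add $u_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(1)]
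We follow Builder's strategy with $r=h$, keeping a large set $T\subseteq V^J$, where $J$ is the current vertex set of the game. At each move we apply Lemma~\ref{lem:attach}, and then apply Lemma~\ref{lem:status}(a) to each pair $jw$ with $j\notin I$. Painter colours this pair $0$ if it is empty, and $*$ otherwise. By the projection property, pairs of colour $0$ remain empty, intact pairs of colour $*$ remain flexible, and intact edges are edges of $G$ in every tuple.

If Builder obtains $h$ vertices with intact pairs of colour $*$, we project to them and use Lemma~\ref{lem:status}(b). If he obtains a clean copy of $H$, we discard the small set of tuples in which two entries coincide or some pair of colour $0$ is adjacent. Each remaining tuple contains an induced $H$.
\end{proof}

\section{Lower bound for graphs with cyclic triangles}\label{sec:C}
In this section we prove Theorem~\ref{thm:lower}(2). Let $H\in\cC$. Suppose that $\eps=o(1)$, and that $G$ is $\eps$-sparse and $H$-free with no anticomplete $(s,\eps n)$-pair, where $s=2^d$ and $d=\lceil(\log n)^\eps\rceil$. We may assume that $d\ge1/\eps$. A quantity is \emph{polynomial} if it is at most $d^{O(1)}$. Thus $\sqrt{\log n}$ exceeds every polynomial quantity.

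Two laws are \emph{close}, written $\approx$, if their total variation distance is $o(1)$. Variables are \emph{nearly independent} if their joint law is close to the product of their laws, and conditional near independence is defined in the same way. Conditional laws on null events are chosen arbitrarily.

\subsection{Links}
Fix a \emph{base measure}, that is, a law $\mu$ on $V$ with $\mu(x)=O(1/n)$ for all $x$. A \emph{message from $x$} is a finite random variable $\sigma$ drawn with fresh randomness from a law that depends only on $x$. The rule for drawing it is its \emph{kernel}. Its \emph{cost} is $I(x;\sigma)$, computed for $x\sim\mu$, and it is \emph{cheap} if its cost is polynomial. Cost is subadditive over messages drawn independently from the same $x$.

Given a law $P$ of $(x,y)\in V^2$, we say that \emph{$y$ is free from $x$} if, for every cheap message $\sigma$ from $x$, the law of $(\sigma,y)$ is close to $\sigma_\mu\otimes\mu$. Here $\sigma_\mu$ is the law of $\sigma$ when $x\sim\mu$. This property is preserved on passing to a close law. A \emph{link} is a law $P\le2^{d^{O(1)}}\mu\otimes\mu$, with both marginals equal to $\mu$, in which at least one coordinate is free from the other. It is \emph{two-way} if each is free from the other. In any link, a cheap message from $x$ and a cheap message from $y$ are nearly independent.

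\begin{lemma}\label{lem:repair}
Suppose that both marginals of $P$ are close to $\mu$, that $I(x;y)$ is polynomial, and that one coordinate is free from the other. Then $P$ is close to a link.
\end{lemma}
\begin{proof}
Let $\theta\ge1/d$ tend to zero slowly, and write $P_1,P_2$ for the marginals. Delete the pairs at which $P>2^{d(I(x;y)+1)}P_1\otimes P_2$, or $P_1>(1+\theta)\mu$, or $P_2>(1+\theta)\mu$. By~\eqref{eq:KL} this removes mass $o(1)$. Divide by $1+2\theta$. The marginals now fall short of $\mu$ by non-negative measures $\alpha,\beta$ of a common mass $m$, where $\theta/3\le m=o(1)$. Add $\alpha\otimes\beta/m$, which is at most $3d\,\mu\otimes\mu$.
\end{proof}

\begin{lemma}\label{lem:link}
For every base measure there is a link $P$ with $P(E)=1-o(1)$ in which $y$ is free from $x$.
\end{lemma}
\begin{proof}
Let $\theta=\sqrt\eps$. If $\mu(S)\ge\theta$, then $S$ contains $\Omega(\theta n)\ge4\eps n$ vertices of measure at least $\theta/2n$. By Lemma~\ref{lem:expand}(b), all but $s$ vertices $x$ satisfy $\mu(N(x)\cap S)\ge\eps\theta/s\ge s^{-2}$. Call the other vertices \emph{exceptional for $S$}.

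Consider the following zero-sum game, in which $x\sim\mu$. The first player chooses a kernel $K(x,\cdot)\le2s^2\mu$ from which $y\in V$ is drawn. The second chooses a message $B\subseteq V$ from $x$ of cost at most $\sqrt{\log n}$. The first player pays
\[
\Pr[(x,y)\notin E]+\Pr[y\in B]-\E\mu(B).
\]
Both strategy sets are compact and convex, and the payoff is affine in each strategy. We show that every $B$ has a reply with payoff $o(1)$.

Put $\phi_x(y)=\E[\one_B(y)-\mu(B)\mid x]$. Draw $k=d^3$ independent copies $B_1,\dots,B_k$ from $x$, and let $\bar\phi=\frac1k\sum_i(\one_{B_i}-\mu(B_i))$. This function has $\mu$-mean zero and is at least $-1$, so $S=\{\bar\phi\le2\theta\}$ has measure at least $\theta$. If $x$ were independent of the $B_i$, it would be exceptional for $S$ with probability $O(s/n)$. By~\eqref{eq:KL}, the true probability is $O(k\sqrt{\log n}/\log n)=o(1)$. By Hoeffding's inequality, each $y$ satisfies $\phi_x(y)>\bar\phi(y)+\theta$ with probability at most $e^{-d^2/2}$. So with probability $1-o(1)$ these $y$ have measure at most $s^{-2}/2$.

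Consequently, for all $x$ outside a set of measure $o(1)$, the set $\{y\in N(x):\phi_x(y)\le3\theta\}$ has measure at least $s^{-2}/2$. Let $K(x,\cdot)$ be $\mu$ conditioned on this set, and let it be $\mu$ for the remaining $x$. The payoff is $o(1)$.

By the minimax theorem, a single $K$ has payoff $o(1)$ against every $B$. Let $P$ be the resulting law of $(x,y)$. Taking $B=\emptyset$ gives $P(E)=1-o(1)$. For a cheap $\sigma$, taking $B=\{y:P(y\mid\sigma)>\mu(y)\}$ shows that $y$ is free from $x$. Now apply Lemma~\ref{lem:repair}.
\end{proof}

\subsection{An embedding theorem}
A \emph{system} consists of a graph $F$ on $[h]$, a link $P_{uv}$ for each edge $uv$, viewed as the law of $(x_u,x_v)$, and a \emph{level} $j(u,v)\in[h]$ for each ordered adjacent pair. We require the following.
\begin{itemize}
\item[$(*)$] For each edge and each common neighbour $w$ of its ends, the ends can be named $u,v$ so that $j(u,w)<j(u,v)$ and $x_u$ is free from $x_w$ in $P_{uw}$.
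\end{itemize}
The \emph{type} of a pair in $V^2$ records whether its entries are equal, adjacent, or distinct and non-adjacent. Spreadness refers to the constants $\eta,C$ of Lemma~\ref{lem:count}.

\begin{prop}\label{prop:embed}
For every system there are a cheap kernel, a number $L\ge2$, and a random variable $\omega$ with the following properties. The variable $\omega$ determines labels $\lambda_v$ and laws $\nu_v$ on $V$ for $v\in[h]$, and types $\chi_{uv}$ for $uv\in E(F)$.
\begin{enumerate}
\item[\rm(a)] The labels are independent, and each is distributed as the message from $x\sim\mu$. Given the labels, the $\chi_{uv}$ are independent, and $\chi_{uv}$ is distributed as the type of $(x_u,x_v)\sim P_{uv}$ given that the messages from $x_u,x_v$ are $\lambda_u,\lambda_v$.
\item[\rm(b)] With probability $1-o(1)$, for every edge $uv$ there is an $L$-spread function on $(V,\nu_u)\times(V,\nu_v)$ that is supported on pairs of type $\chi_{uv}$.
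\item[\rm(c)] For every non-edge $uv$ of $F$, the law $\E_\omega[\nu_u\otimes\nu_v]$ is close to a two-way link.
\end{enumerate}
\end{prop}

\begin{proof}
Replacing $d$ by a power of itself, we may assume that every link in the system has mutual information at most $d$. Put $\kappa_j=d^{-10^j}$ and $\kappa=\kappa_h$.

\medskip\noindent\textbf{The potential.} Fix an edge $uv$, let $(x,y)=(x_u,x_v)\sim P_{uv}$, and put $\alpha=\kappa_{j(u,v)}$ and $\beta=\kappa_{j(v,u)}$. For finite variables $\zeta,\tau$ that are jointly distributed with $(x,y)$, define
\[
\Phi(\tau\mid\zeta)=I(x;y\mid\zeta,\tau)+\alpha I(x;\tau\mid\zeta)+\beta I(y;\tau\mid\zeta).
\]
Let $\Psi_{uv}(\zeta)$ be the minimum of $\Phi(\tau\mid\zeta)$ over all $\tau$ that determine the type of $(x,y)$. Define the \emph{defect} by $\Delta(\zeta)=I(x;y\mid\zeta)-\min_\sigma\Phi(\sigma\mid\zeta)\ge0$, where $\sigma$ is arbitrary. These minima are attained, by compactness and Carath\'eodory's theorem, since we are writing finitely many laws as mixtures so as to minimize the average of a continuous function.

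The chain rule gives
\begin{equation}\label{eq:chain}
\Phi((\tau,\sigma)\mid\zeta)=\Phi(\sigma\mid\zeta,\tau)+\alpha I(x;\tau\mid\zeta)+\beta I(y;\tau\mid\zeta).
\end{equation}
Let $m$ be drawn from $(x,\zeta)$ with fresh randomness. Then $I(x;y\mid\zeta,m)=I(x;y\mid\zeta)-I(m;y\mid\zeta)$, and likewise
\begin{align}
\Phi(\tau\mid\zeta,m)&=\Phi(\tau\mid\zeta)-(1-\beta)I(m;y\mid\zeta,\tau)-\beta I(m;y\mid\zeta)-\alpha I(m;\tau\mid\zeta)\notag\\
&\le\Phi(\tau\mid\zeta)-\kappa I(m;y,\tau\mid\zeta).\label{eq:mono}
\end{align}
Also,~\eqref{eq:chain} with $m$ in place of $\tau$ gives
\begin{equation}\label{eq:defect}
\Delta(\zeta,m)+(1-\beta)I(m;y\mid\zeta)\le\Delta(\zeta)+\alpha I(x;m\mid\zeta).
\end{equation}
The symmetric statements hold for $y$. In particular, conditioning on a variable drawn from one end never increases $\Psi_{uv}$.

\medskip\noindent\textbf{The labels.} Given a kernel, let $\lambda_u$ denote its message from $x_u$. Choose a kernel that minimizes
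\[
\sum_{uv\in E(F)}\Psi_{uv}(\lambda_u,\lambda_v)+\kappa^{10}\cdot(\text{cost of the kernel})
\]
to within $\kappa^{10}$. Taking $\tau$ to be the type shows that $\Psi_{uv}\le2d$ for every kernel, so the chosen kernel is cheap. For each edge, fix $\tau_{uv}$ attaining $\Psi_{uv}(\lambda_u,\lambda_v)$. From now on $P_{uv}$ denotes the joint law of $(x_u,x_v,\lambda_u,\lambda_v,\tau_{uv})$. It satisfies
\begin{equation}\label{eq:size}
I(x_u;x_v\mid\lambda_u,\lambda_v,\tau_{uv})\le2d,\qquad I(x_u;\tau_{uv}\mid\lambda_u,\lambda_v)\le2d/\kappa_{j(u,v)}.
\end{equation}

\begin{claim}\label{cl:labels}
Let $uv$ be an edge, $\zeta=(\lambda_u,\lambda_v)$ and $\tau=\tau_{uv}$. Draw $m$ from $(x,\lambda_u)$ and $m'$ from $(y,\lambda_v)$ with fresh randomness, where $I(x;m\mid\lambda_u)$ and $I(y;m'\mid\lambda_v)$ are at most $d^2/\kappa$. Then $\Delta(\zeta,\tau,m,m')\le\kappa^8$. Moreover, $m$ is nearly independent of $(y,\lambda_v,\tau)$ given $\lambda_u$, and symmetrically for $m'$.
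\end{claim}
\begin{poc}
Enlarge the kernel by appending to every label one variable drawn like $m$ and one drawn like $m'$. No term $\Psi$ increases, the term for $uv$ becomes at most $\Psi_{uv}(\zeta,m,m')$, and the cost grows by at most $2d^2/\kappa$. By the choice of the kernel and~\eqref{eq:mono},
\[
\Phi(\tau\mid\zeta)-\kappa^8\le\Psi_{uv}(\zeta,m,m')\le\Phi(\tau\mid\zeta,m,m')\le\Phi(\tau\mid\zeta)-\kappa I(m;y,\tau\mid\zeta).
\]
So $\tau$ is within $\kappa^8$ of optimal given $(\zeta,m,m')$. Comparing it with each $(\tau,\sigma)$ by means of~\eqref{eq:chain} bounds the defect. We also get $I(m;y,\tau\mid\zeta)\le\kappa^7$. Finally, $(\lambda_u,m)$ and $\lambda_v$ are cheap messages from opposite ends of a link, so they are nearly independent. The last two facts give the second assertion.
\end{poc}

\noindent\textbf{The variable $\omega$.} Draw independent labels $\lambda_1,\dots,\lambda_h$. Then draw each $\tau_{uv}$ independently from $P_{uv}(\cdot\mid\lambda_u,\lambda_v)$. Let $\omega$ list all these variables, let $\PP$ be its law, and let $\chi_{uv}$ be the type determined by $\tau_{uv}$. Then (a) holds.

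For each $u$ we define a law $\PP_u$ of $(x_u,\omega)$. Draw $x_u\sim\mu$ and its label $\lambda_u$. Independently for each neighbour $w$ of $u$, draw the \emph{block} $(\lambda_w,\tau_{uw})$ from $P_{uw}(\cdot\mid x_u,\lambda_u)$. Draw the other labels, and then the other $\tau$'s, as under $\PP$. Let $\nu_u$ be the conditional law of $x_u$ given $\omega$ under $\PP_u$. It depends only on $\lambda_u$ and the blocks at $u$.

By~\eqref{eq:size}, each block has mutual information at most $d+2d/\kappa$ with $x_u$ given $\lambda_u$. So any collection of blocks at $u$ can serve as $m$ in Claim~\ref{cl:labels}. It follows that the blocks are nearly mutually independent given $\lambda_u$. As $\lambda_w$ is also nearly independent of $\lambda_u$,
\begin{equation}\label{eq:star}
\text{the law of $\omega$ under $\PP_u$ is close to $\PP$.}
\end{equation}

\begin{claim}\label{cl:couple}
For each edge $uv$ there is a law $\QQ$ of $(x,y,\omega)$ under which the laws of $(x,\omega)$ and $(y,\omega)$ are close to $\PP_u$ and $\PP_v$, the pair $(x,y)$ has type $\chi_{uv}$, $I(x;y\mid\omega)\le2d$, and $\Delta(\omega)=o(\kappa_1)$.
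\end{claim}
\begin{poc}
Partition $(N(u)\cup N(v))\setminus\{u,v\}$ into $W_u\subseteq N(u)$ and $W_v\subseteq N(v)$. By $(*)$, we can do this so that each $w\in W_v\cap N(u)$ has $j(u,w)<j(u,v)$ and $x_u$ free from $x_w$, and symmetrically for $W_u\cap N(v)$. Start with $(x,y,\lambda_u,\lambda_v,\tau_{uv})\sim P_{uv}$ and draw, in this order:
\begin{itemize}
\item $m=(\lambda_w,\tau_{uw})_{w\in W_u}$, with each block drawn from $P_{uw}(\cdot\mid x,\lambda_u)$;
\item $m'=(\lambda_w,\tau_{vw})_{w\in W_v}$, in the same way from $(y,\lambda_v)$;
\item $t=(\tau_{uw})_{w\in W_v\cap N(u)}$, with each entry drawn from $P_{uw}(\cdot\mid x,\lambda_u,\lambda_w)$;
\item $t'=(\tau_{vw})_{w\in W_u\cap N(v)}$, in the same way from $y$ and the labels.
\end{itemize}
Then draw the rest of $\omega$ as under $\PP$. We make one modification. An entry $\tau_{uw}$ of $t$ is replaced by a new symbol $\bot$ if
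\[
P_{uw}(\tau_{uw}\mid x,\lambda_u,\lambda_w)>2^{3d^2/\kappa_{j(u,w)}}P_{uw}(\tau_{uw}\mid\lambda_u,\lambda_w),
\]
and likewise for $t'$. Under $P_{uw}$ this event has probability $o(1)$, by~\eqref{eq:KL} and~\eqref{eq:size}.

The modification ensures that, given the earlier data, the mutual information of $t$ and $x$ is $O(\sum_wd^2/\kappa_{j(u,w)})$. Since $j(u,w)<j(u,v)$, its product with $\alpha$ is $O(d^{-88})=o(\kappa_1)$. The same holds for $t'$ and $\beta$. By Claim~\ref{cl:labels} and two applications of~\eqref{eq:defect}, we get $\Delta(\omega)=o(\kappa_1)$. The same results show that under $\QQ$, each of $m,m',t,t'$ is nearly independent of the end from which it was \emph{not} drawn, given the earlier data. The bound on $I(x;y\mid\omega)$ follows from~\eqref{eq:size}, as every later variable is drawn from one end.

Let $\xi$ denote the part of $\omega$ drawn so far. We show by induction that the laws of $(x,\xi)$ and $(y,\xi)$ are close to their laws under $\PP_u$ and $\PP_v$. Initially they are equal. Suppose the next variable $z$ is drawn from $x$; the other case is symmetric. Up to the modification, $z$ has the same conditional law given $(x,\xi)$ as under $\PP_u$. So the statement for $x$ persists. By~\eqref{eq:star}, $(\xi,z)$ then has nearly the same law under $\QQ$ and $\PP_v$.

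To extend the statement for $y$, it now suffices that $z$ is nearly independent of $y$ given $\xi$ under both laws. We saw this for $\QQ$. Under $\PP_v$, each $\tau_{uw}$ with $w\ne v$ is drawn from the labels alone, and $\lambda_w$ is drawn independently if $w\notin N(v)$. If $w\in W_u\cap N(v)$, then $\lambda_w$ is nearly independent of $(y,\lambda_v)$, because $x_v$ is free from $x_w$, and given $(y,\lambda_v)$ it is independent of the other blocks at $v$. This completes the induction. The rest of $\omega$ is drawn in the same way under all three laws.
\end{poc}

\noindent\textbf{Proof of (b).} Work under $\QQ$, and choose $\sigma$ to minimize $I(x;y\mid\omega,\sigma)+2\kappa_1J$, where $J=I(x;\sigma\mid\omega)+I(y;\sigma\mid\omega)$. Since $\alpha,\beta\le\kappa_1$, the minimum is at least $I(x;y\mid\omega)-\Delta(\omega)+\kappa_1J$. It is also at most $I(x;y\mid\omega)$. Hence $J=o(1)$ and $I(x;y\mid\omega,\sigma)\le2d$. So for all $\omega$ outside an event of $\PP$-probability $o(1)$, some value of $\sigma$ gives a conditional law $Q$ of $(x,y)$ with marginals $Q_1\approx\nu_u$ and $Q_2\approx\nu_v$, and with mutual information at most $d^2$. We claim that
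\begin{equation}\label{eq:hyper}
Q(A\times B)\le\big(Q_1(A)Q_2(B)\big)^{1-2\kappa_1}\qquad\text{for all }A,B\subseteq V.
\end{equation}
Indeed, $\sigma$ cannot be improved by refinement, so every $\sigma'$ satisfies, under $Q$,
\[
I(x,y;\sigma')\ge(1-2\kappa_1)\big(I(x;\sigma')+I(y;\sigma')\big).
\]
Let $\sigma'$ be a bit that equals $1$ with probability $\delta$, in which case $(x,y)$ has law $Q(\cdot\mid A\times B)$. Then $I(x,y;\sigma')=\delta\log(1/Q(A\times B))+O_Q(\delta^2)$, while $I(x;\sigma')\ge\delta\log(1/Q_1(A))$ and $I(y;\sigma')\ge\delta\log(1/Q_2(B))$. Letting $\delta\to0$ with $Q$ fixed proves~\eqref{eq:hyper}.

Let $g=Q/(\nu_u\otimes\nu_v)$ at the pairs where $Q_1\le(1+\eta/4)\nu_u$, $Q_2\le(1+\eta/4)\nu_v$ and $0<Q\le2^{d^3}Q_1\otimes Q_2$, and let $g=0$ elsewhere. Then $g\le L:=2^{d^3+1}$, and $\E g=1-o(1)$ by~\eqref{eq:KL}. If $z=\nu_u(A)\nu_v(B)$, then~\eqref{eq:hyper} gives $\E\,g\one_A\one_B\le(1+\eta/4)^2z^{1-2\kappa_1}$. This is at most $(1+\eta)z$ if $z\ge2^{-d^8}$, and at most $L^{-C\log L}$ otherwise. So $g$ is $L$-spread.

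\medskip\noindent\textbf{Proof of (c).} Let $uv$ be a non-edge. Draw $(x,\omega)\sim\PP_u$ and then $y\sim\nu_v$. By~\eqref{eq:star}, the law of $(x,y)$ is close to $\E[\nu_u\otimes\nu_v]$, and its marginals are close to $\mu$. Also $I(x;y)\le I(x;\omega)$ is polynomial.

Let $\sigma$ be a cheap message from $x$. For each $w\in N(u)$, the variable $\sigma$ together with the labels of the other neighbours of $u$ is a cheap message from $x$, and so is nearly independent of $\lambda_w$. Hence $\sigma$ is nearly independent of $(\lambda_w)_{w\ne u}$. As $v$ is not adjacent to $u$, the vertex $y$ is drawn from these labels using fresh randomness. So $y$ is free from $x$. By symmetry $x$ is free from $y$, and Lemma~\ref{lem:repair} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}(2)}
We apply Proposition~\ref{prop:embed} twice. The first application will control the non-edges in the second. Let $\delta=\eta/10h^2$, and take $\gamma$ from Lemma~\ref{lem:local}. Note that every link gives mass $o(1)$ to pairs of equal vertices.

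\begin{claim}\label{cl:base}
There is a base measure for which every two-way link $P$ satisfies $\lim P(E)\le3\delta$.
\end{claim}
\begin{poc}
Let $\mu$ be uniform. Choose a two-way link $P^*$ for which $\lim P^*(E)$ is within $\gamma^2\delta$ of the supremum over all two-way links. Averaging with its transpose, we may assume that $P^*$ is symmetric.

Form a system on the complete graph, with $P^*$ on the edges of $H$ and $\mu\otimes\mu$ on its non-edges. Let $j(u,v)\in[h-1]$ be the residue of $v-u$ modulo $h$. Every third vertex lies on one of the two cyclic arcs between $u$ and $v$, so $(*)$ holds. Apply Proposition~\ref{prop:embed}, and let $q(\lambda,\lambda')=P^*(E\mid\lambda,\lambda')$, with $q=0$ on null events.

As $G$ is $\eps$-sparse, with probability $1-o(1)$ every non-edge of $H$ receives the type ``distinct and non-adjacent''. All edges of $H$ receive the type ``adjacent'' with probability at least $\E\prod_{u<v}q(\lambda_u,\lambda_v)$. If this were at least $\gamma$, then (b) and Lemma~\ref{lem:count} would give an induced $H$. So Lemma~\ref{lem:local} provides a function $w_0$ of the label. Put $w(x)=\E[w_0(\lambda)\mid x]$ and $\bar w=\E_\mu w\ge\gamma$. The two labels of a link are nearly independent, so
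\[
\sum_{(x,y)\in E}w(x)w(y)P^*(x,y)\le\delta\bar w^2+o(1).
\]

We show that $\mu'=w\mu/\bar w$ is the required base measure. Suppose that $P'$ is a two-way link for $\mu'$ with $\lim P'(E)>3\delta$, and put
\[
P^{**}=(1-w\otimes w)P^*+\bar w^2P'.
\]
Let $\sigma$ be a message from $x$ that is cheap for $\mu$. It is also cheap for $\mu'\le\mu/\gamma$. Apply the freeness of $P^*$ to $\sigma$ together with a coin of bias $w(x)$. This shows that the image of $(w\otimes w)P^*$ under $(\sigma,y)$ is close to $\bar w^2\sigma_{\mu'}\otimes\mu'$, and so is the image of $\bar w^2P'$. Hence $P^{**}$ and $P^*$ have close images under $(\sigma,y)$. The same holds with $x$ and $y$ exchanged. By Lemma~\ref{lem:repair}, $P^{**}$ is close to a two-way link for $\mu$. But $\lim P^{**}(E)\ge\lim P^*(E)+2\gamma^2\delta$, contradicting the choice of $P^*$.
\end{poc}

Use the base measure from Claim~\ref{cl:base}, and orient $H$ so that all triangles are directed cycles. On each arc $u\to v$, place the link from Lemma~\ref{lem:link} with $x_v$ free from $x_u$, and set $j(u,v)=2$ and $j(v,u)=1$. A common neighbour $w$ of $u$ and $v$ satisfies $w\to u$, so $(*)$ holds. Apply Proposition~\ref{prop:embed} with $F=H$.

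By (a) and the near independence of the two labels of a link, all edges receive the type ``adjacent'' with probability $1-o(1)$. By (c) and Claim~\ref{cl:base}, for each non-edge $uv$ the expected $\nu_u\otimes\nu_v$-measure of the equal or adjacent pairs is at most $3\delta+o(1)$. So, by Markov's inequality, with probability at least $1/2$ all these measures are at most $\eta$. In that case the indicator of distinct non-adjacent pairs is $L$-spread for each non-edge. Now (b) and Lemma~\ref{lem:count} give an induced copy of $H$, a contradiction. \qed

\section{Constructions for Theorem~\ref{thm:upper}}\label{sec:upper}
\subsection{Dispersers}
A relation $x\to y$ between probability spaces $X$ and $Y$ is a \emph{$(D,d,\beta)$-disperser} if every $f\colon X\to[0,1]$ with $\E f\ge2^{-D}$ satisfies
\[
\Pr_y\big[\E_xf(x)\one_{x\to y}<2^{-d}\,\E f\big]\le\beta .
\]
Adding unused independent coordinates to $X$ or $Y$ preserves this property.

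\begin{lemma}\label{lem:disp}\leavevmode
\begin{enumerate}
\item[\rm(a)] Given $(D,d_i,\beta_i)$-dispersers from $X$ to $Y_i$, the relation ``$x\to y_i$ for all $i$'' from $X$ to $\prod_iY_i$ is a $(D-\sum d_i,\sum d_i,\sum\beta_i)$-disperser.
\item[\rm(b)] In a $(D,d,\beta)$-disperser, let $B\subseteq Y$ have measure at least $2\beta$. Then the points $x$ with $\Pr_y[x\to y,\ y\in B]<\beta2^{-d}$ have measure less than $2^{-D}$.
\item[\rm(c)] Fix $\beta>0$, and suppose that $s=\lceil2^{d+1}/\beta\rceil\le\sqrt n$. Take $n$ independent samples from $X$, and a $(3\log n,d,\beta)$-disperser from $X$ to itself. With high probability, every $s$ of the samples send arcs to all but fewer than $3\beta n$ of the others.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), reveal the $y_i$ in turn, each time multiplying $f$ by $\one_{x\to y_i}$. For (b), apply the definition to the indicator of these points.

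For (c), fix $s$ samples and reveal them in turn. While the set of points receiving no arc has measure at least $2\beta$, each sample reduces this measure by $\beta2^{-d}$, except with probability $n^{-3}$. At most $s/2$ such reductions can occur. So the final measure is at least $2\beta$ with probability at most $2^sn^{-3s/2}$. Otherwise, by Hoeffding's inequality, this set contains $3\beta n$ other samples with probability at most $e^{-2\beta^2n}$. Now take a union bound over at most $n^s$ choices.
\end{proof}

Put $\gamma=\eps/200$. A \emph{cycle} consists of relations $X\to Y\to Z\to X$ with no triple $x\to y\to z\to x$. Its \emph{$t$-fold amplification at $Y$} has spaces $X^t$, $[t]\times Y$ and $Z^t$. Here $x\to(j,y)$ if $x_j\to y$, and $(j,y)\to z$ if $y\to z_j$, and $z\to x$ if $z_j\to x_j$ for all $j$. This is again a cycle.

\begin{lemma}\label{lem:amp}
Amplification at $Y$ changes the disperser parameters of the three relations as follows, provided that $D\ge4$ in the first line:
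\begin{align*}
X\to Y:&\quad(D,d,\gamma)\mapsto(\gamma tD/4-1,\ d+\log(4/\gamma^2),\ 3\gamma),\\
Y\to Z:&\quad(D,d,\beta)\mapsto(D,\ d+\log t,\ \beta),\\
Z\to X:&\quad(D,d,\beta)\mapsto(D-td,\ td,\ t\beta).
\end{align*}
\end{lemma}
\begin{proof}
The third line is Lemma~\ref{lem:disp}(a). For the second, use an index $j$ with $\E f(j,\cdot)\ge\E f$.

For the first, let $\E f\ge2^{1-\gamma tD/4}$, and suppose that the set $B$ of bad $(j,y)$ has measure greater than $3\gamma$. Then the set $J$ of indices $j$ whose section $B_j$ has measure at least $2\gamma$ satisfies $|J|>\gamma t$. Consider the points $x$ for which $x_j$ is exceptional for $B_j$, in the sense of Lemma~\ref{lem:disp}(b), for at least half of the $j\in J$. They have measure at most $2^{|J|-D|J|/2}\le\E f/2$. Every other $x$ sends arcs to a subset of $B$ of measure at least $\gamma^22^{-d}/2$. So $\E f(x)\one_{x\to(j,y)}\one_B(j,y)\ge\gamma^22^{-d}\E f/4$, contradicting the definition of $B$.
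\end{proof}

\begin{lemma}\label{lem:cycle}
For all large $K$ there is a cycle of three $(\gamma K^4/10,O(K^3),3\gamma)$-dispersers.
\end{lemma}
\begin{proof}
Let $a=K^2$ and $N=8K^3$. Let $Z=\F_2^N$, let $X$ be the set of affine maps $\F_2^a\to Z$, and let $Y$ be the set of affine maps $Z\to\F_2^K$, all with the uniform measure. Put $z\to x$ if $z$ is in the image of $x$, put $y\to z$ if $y(z)=0$, and put $x\to y$ if $y\circ x$ has no zero. This is a cycle. Below, $f$ is a test function with mean $\alpha$.

\emph{The relation $Z\to X$ is an $(a/2,N+1,2^{2-a/2})$-disperser.} The $2^a$ values of a random $x$ are uniform and pairwise independent. By Chebyshev's inequality, one of them has $f\ge\alpha/2$, except with probability $4/(\alpha2^a)$.

\emph{The relation $Y\to Z$ is an $(N/2,K+1,2^{K+2-N/2})$-disperser.} The functions $y\mapsto\one_{y(z)=0}-2^{-K}$, for $z\in Z$, are orthogonal and have squared norm at most $2^{-K}$. By Bessel's inequality, at most $2^{K+2}/\alpha$ of them have inner product less than $-2^{-K-1}\alpha$ with $f$.

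\emph{The relation $X\to Y$ is a $(K^4,a+3,2^{-K/2})$-disperser.} Among the $2^{N+1}$ affine functions $\phi\colon Z\to\F_2$, let $W_x$ be the set of those with $\phi\circ x\equiv1$. It contains the constant function $1$ and is a coset of codimension at most $a+1$, so $|W_x|\ge2^{N-a}$. Let $S$ be the set of $\phi$ with $\E f(x)\one_{\phi\in W_x}\ge2^{-a-3}\alpha$, and let $\rho=|S|/2^{N+1}$. Then $\E f(x)|W_x\setminus S|\le2^{N-a-2}\alpha$. So at least half of the mass of $f$ lies on points $x$ with $|W_x\cap S|\ge2^{N-a-1}$.

Put $m=N/2$. For such $x$, the set $W_x\cap S$ contains at least $2^{m(N-a-2)}$ ordered $m$-tuples with linearly independent linear parts. A fixed tuple of this kind lies in $W_x$ with probability $2^{-m(a+1)}$. Therefore
\[
\tfrac\alpha2\,2^{m(N-a-2)}\le|S|^m2^{-m(a+1)}=\rho^m2^{m(N-a)}.
\]
If $\alpha\ge2^{-K^4}$, this gives $\rho\ge2^{-K/4-3}$. The $2^K-1$ non-trivial linear combinations of the coordinates of a random $y$ are uniform and pairwise independent. So one of them, say $\phi$, lies in $S$, except with probability at most $2^{-K/2}$. Then $x\to y$ whenever $\phi\in W_x$, as required.

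Now amplify $K^2$-fold at $X$. By Lemma~\ref{lem:amp}, the relations $X\to Y$, $Y\to Z$ and $Z\to X$ become dispersers with parameters
\[
(K^4,O(K^2),2^{-K/2}),\qquad(2K^3,O(K^3),\gamma),\qquad(\gamma K^4/8-1,O(K^3),3\gamma).
\]
A further $K$-fold amplification at $Z$ gives the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}
Let $D=4\log n$, $\ell=\lceil(D+1)/\gamma\rceil$ and $m=\lceil2\ell^2/\gamma\rceil$. Let $S$ and $S'$ be independent lists of $\ell$ uniform elements of $[m]$, and let $a\in[m]$ be uniform.

By Markov's inequality, ``$S\cap S'=\emptyset$'' is a $(D,1,\gamma)$-disperser from $S$ to $S'$. Also, ``$a\in S$'' is a $(D,\log(2m),\gamma)$-disperser from $S$ to $a$. Indeed, if $B$ is the set of bad $a$, then at least half of the mass of $f$ lies on lists that avoid $B$. So $2^{-D-1}\le(1-|B|/m)^\ell$, and hence $|B|\le\gamma m$.

\medskip\noindent\textbf{Construction of $G_2$.} Give each of $n$ vertices $v$ an independent random pair $(a_v,S_v)$. Put $u\to v$ if
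\[
a_v\in S_u\qquad\text{and}\qquad S_u\cap S_v=\emptyset,
\]
and join $u$ to $v$ if $u\to v$ or $v\to u$. If both hold, orient the edge either way. Two in-neighbours of $v$ have $a_v$ in both their lists, so they are non-adjacent. Hence every triangle is a directed cycle, and $G_2\in\cC$. By Lemma~\ref{lem:disp}(a) and (c), with high probability there is no anticomplete $(s,6\gamma n)$-pair, where $s=O(m/\gamma)=O((\log n)^2)$.

\medskip\noindent\textbf{Construction of $G_1$.} Take the cycle from Lemma~\ref{lem:cycle} with $K=\lceil(10D/\gamma)^{1/4}\rceil$. In addition to $(a_v,S_v)$, give each vertex independent random points $x_v,y_v,z_v$ of its three spaces. Put $u\to v$ if the two conditions above hold and also
\[
x_u\to y_v,\qquad y_u\to z_v,\qquad z_u\to x_v .
\]
As before, any triangle is a directed cycle $u\to v\to w\to u$. This would give $x_u\to y_v\to z_w\to x_u$, so $G_1$ is triangle-free. The five conditions involve independent coordinates of $v$, so together they form a $(3\log n,O(K^3),11\gamma)$-disperser. With high probability there is no anticomplete $(s,33\gamma n)$-pair, where $s=2^{O((\log n)^{3/4})}$.

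\medskip
In both graphs, every independent set has fewer than $33\gamma n+s$ vertices. In-neighbourhoods and out-neighbourhoods are independent sets, so both graphs are $\eps$-sparse. \qed

\section{Pure pairs and clique density}\label{sec:cor}
\begin{proof}[Proof of Corollary~\ref{cor:pure}]
The graphs in Theorem~\ref{thm:upper} have no complete pair with a side larger than $\eps n$. As $\eps$ is arbitrary, they and their complements show that the conditions are necessary. Conversely, R\"odl's theorem~\cite{Rodl} states that for all $H$ and $\eps>0$ there is $\delta>0$ such that every $H$-free graph has an induced subgraph on at least $\delta n$ vertices which is $\eps$-sparse or has $\eps$-sparse complement. Apply Theorem~\ref{thm:lower} to this subgraph or to its complement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clique}]
Choose $H\notin\overline\cG$, taking it in $\cT$ in case (1) and in $\cC$ in case (2), and let $\eps$ be given by Theorem~\ref{thm:lower}. Put $m=\lceil8\eps^{-t}\rceil$, and let $r$ be the Ramsey number $R(h,m)$.

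Let $G\in\cG$ have $\varrho_r(G)\ge\rho$. By Szemer\'edi's regularity lemma, as in~\cite[Lemma 2.3]{BLWX}, there is $\rho'=\rho'(\rho,r)>0$ such that, for any fixed $\xi>0$, the graph $G$ has $r$ disjoint sets of equal linear size that are pairwise $\xi$-regular with density at least $\rho'$. Take $\xi$ small. If $h$ of these sets had pairwise densities at most $1-1/m$, the induced counting lemma would give an induced $H$ in $\overline G$. So some $m$ of them have pairwise densities greater than $1-1/m$. On their union $U$, the graph $\overline G$ has average degree at most $2|U|/m$. Hence there is $W\subseteq U$ with $|W|\ge|U|/2$ such that $\overline G[W]$ is $\eps^t$-sparse. Apply Theorem~\ref{thm:lower} to $\overline G[W]$ a total of $t-1$ times, each time continuing inside the linear side of the pair found.

For the last assertion, the complements of the graphs in Theorem~\ref{thm:upper} have $\varrho_r\ge1/2$ once $\eps$ is small in terms of $r$.
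\end{proof}

\section{Concluding remarks}\label{sec:end}
Theorem~\ref{thm:main} determines the type of growth of $s_\cG(n,\eps)$, but not the exponents. We made no attempt to optimize them, and our proofs of Theorem~\ref{thm:lower}(1) and (2) give no explicit value of $\eps$. The middle case seems the most interesting.

\begin{ques}
What is the supremum of the exponents $c$ for which large triangle-free graphs always have an anticomplete $(2^{(\log n)^c},\Omega(n))$-pair? Is there a single $c>0$ that works for sparse $H$-free graphs for every $H\in\cC$?
\end{ques}

The value of $r$ in Corollary~\ref{cor:clique} comes from Ramsey's theorem and is presumably far too large. For monotone paths, the analogous threshold is known exactly~\cite{BLWX,HLY}.

\begin{ques}
Let $H$ be triangle-free. What is the least $r$ such that every $H$-free graph $G$ with $\varrho_r(\overline G)=\Omega(1)$ has an anticomplete $(n^{\Omega(1)},\Omega(n))$-pair?
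\end{ques}

\begin{thebibliography}{99}
\bibitem{BLWX} D.~Brada\v{c}, H.~Liu, Z.~Wu and Z.~Xu. Clique density vs blowups. arXiv:2410.07098, 2024.
\bibitem{CFSSS} M.~Chudnovsky, J.~Fox, A.~Scott, P.~Seymour and S.~Spirkl. Pure pairs. III. Sparse graphs with no polynomial-sized anticomplete pairs. \emph{J. Graph Theory} 95, 2020. arXiv:1810.00058.
\bibitem{CSSS} M.~Chudnovsky, A.~Scott, P.~Seymour and S.~Spirkl. Pure pairs. I. Trees and linear anticomplete pairs. \emph{Adv. Math.} 375, 2020.
\bibitem{CFS} D.~Conlon, J.~Fox and B.~Sudakov. Recent developments in graph Ramsey theory. In \emph{Surveys in Combinatorics 2015}, Cambridge University Press, 2015.
\bibitem{EHP} P.~Erd\H{o}s, A.~Hajnal and J.~Pach. A Ramsey-type theorem for bipartite graphs. \emph{Geombinatorics} 10, 2000.
\bibitem{FHHK} Y.~Filmus, H.~Hatami, K.~Hosseini and E.~Kelman. Sparse graph counting and Kelley--Meka bounds for binary systems. arXiv:2311.12248, 2023.
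\bibitem{FPT} J.~Fox, J.~Pach and C.~D.~T\'oth. Tur\'an-type results for partial orders and intersection graphs of convex sets. \emph{Israel J. Math.} 178, 2010.
\bibitem{GHW} A.~Gir\~ao, Z.~Hunter and Y.~Wigderson. Blowups of triangle-free graphs. \emph{Adv. Comb.} 2025:10.
\bibitem{HLY} Y.~Hu, Z.~Lyu and C.~Yang. A sharp Ramsey theorem for admissible colorings of ordered cliques. arXiv:2607.19760, 2026.
\bibitem{KLM} Z.~Kelley, S.~Lovett and R.~Meka. Explicit separations between randomized and deterministic number-on-forehead communication. In \emph{STOC}, 2024.
\bibitem{KM} Z.~Kelley and R.~Meka. Strong bounds for 3-progressions. In \emph{FOCS}, 2023.
\bibitem{Nair} C.~Nair. Equivalent formulations of hypercontractivity using information measures. In \emph{International Zurich Seminar on Communications}, 2014.
\bibitem{Nik} V.~Nikiforov. Graphs with many $r$-cliques have large complete $r$-partite subgraphs. \emph{Bull. Lond. Math. Soc.} 40, 2008.
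\bibitem{PT} J.~Pach and I.~Tomon. Ordered graphs and large bi-cliques in intersection graphs of curves. \emph{European J. Combin.} 82, 2019.
\bibitem{RT} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{SODA}, 2012.
\bibitem{Rodl} V.~R\"odl. On universality of graphs with uniformly distributed edges. \emph{Discrete Math.} 59, 1986.
\end{thebibliography}

\end{document}
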